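\documentclass[12pt,twoside]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Db}{{\rm D}^{\rm b}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\Stab}{{\rm Stab}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Spin}{{\rm Spin}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Symp}{{\rm Symp}}
\newcommand{\Ot}{\widetilde{\rm O}{}^+}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\kp}{{\mathcal P}}
\newcommand{\kd}{{\mathcal D}}
\newcommand{\km}{{\mathcal M}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IQ}{\mathbb{Q}}
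\newcommand{\IZ}{\mathbb{Z}}

\begin{document}

\title[On the finite quotients...]{On the finite quotients of the autoequivalence group of a K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the autoequivalence group of the derived category of a K3 surface need not be residually finite or linear, even modulo shifts. In fact, for all but finitely many Picard lattices of rank at least $14$, the fourth power of the twist along the structure sheaf lies in every subgroup of finite index. The same holds for Dehn twists along vanishing cycles in the symplectic mapping class group of a polarised K3 surface of large degree.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a complex projective K3 surface. Mirror symmetry compares the group $\Aut(\Db(X))$ of autoequivalences of its derived category with a symplectic mapping class group, and the spherical twists of \cite{ST} with Dehn twists. Bridgeland \cite{Br} conjectured a description of this group in terms of the fundamental group of a hyperplane complement in a period domain. For Picard number one the conjecture was proved by Bayer and Bridgeland \cite{BB}, and there $\Aut(\Db(X))$ is virtually free modulo shifts.

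A basic question about such a group is whether it is residually finite, that is, whether every non-trivial element survives in some finite quotient. The groups with which $\Aut(\Db(X))$ is usually compared have this property: arithmetic groups, braid groups, mapping class groups of Riemann surfaces \cite{Gr}, and finitely generated groups of automorphisms of a variety \cite{BL}. A related question is whether the group is linear. The action on cohomology does not help with either question, since it kills the square of every spherical twist.

In this paper we answer both questions in the negative. Write $\rho(X)$ for the Picard number and $T_{\ko}$ for the spherical twist along $\ko_X$, which has infinite order modulo shifts.

\begin{thm}\label{main}
There is a constant $c$ with the following property. If $\rho(X)\geq 14$ and $|\det \NS(X)|\geq c$, then $T_\ko^4$ and the shift $[4]$ lie in every finite index subgroup of $\Aut(\Db(X))$, and in the kernel of every finite-dimensional representation over any field. In particular, the groups $\Aut(\Db(X))$ and $\Aut(\Db(X))/\IZ[1]$ are neither residually finite nor linear.
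\end{thm}

The condition on the determinant excludes only finitely many lattices. The theorem is deduced from a statement about fundamental groups, Theorem \ref{periodthm}, which also applies on the other side of the mirror. Let $\km_d$ be the moduli stack of smooth K3 surfaces with a primitive ample class of square $2d$.

\begin{thm}\label{symplectic}
For all sufficiently large $d$ the following holds.
\begin{enumerate}
\item The group $\pi_1(\km_d)$ is not residually finite. The monodromy of any local system of finite rank on $\km_d$ around a nodal degeneration has order dividing $4$.
\item Let $(S,H)\in\km_d$ and let $\omega$ be a K\"ahler form of class $H$. The group $\pi_0\Symp(S,\omega)$ is not residually finite. The fourth power of the Dehn twist along the vanishing cycle of any nodal degeneration of $(S,H)$ lies in all of its finite index subgroups.
\end{enumerate}
\end{thm}

We also obtain examples of smaller Picard number and of higher dimension.

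\begin{proposition}\label{further}
For every $\rho$ with $5\leq\rho\leq 20$ there is a K3 surface $X$ of Picard number $\rho$ such that $\Aut(\Db(X^{[n]}))/\IZ[1]$ is not residually finite for any $n\geq1$, where $X^{[n]}$ is the Hilbert scheme of $n$ points.
\end{proposition}

The arithmetic input is Deligne's theorem \cite{De} that the preimage of $\Sp_4(\IZ)$ in the universal cover of $\Sp_4(\IR)$ is not residually finite. The idea of finding such a central extension in the normal circle bundle of a locally symmetric subvariety is due to Toledo \cite{To}, who used it to construct projective varieties whose fundamental group is not residually finite. Krannich and Randal-Williams \cite{KRW} applied Deligne's theorem to mapping class groups of high-dimensional manifolds.

In our situation the difficulty is that each of the deleted hyperplanes is crossed by infinitely many others. We show that, once the determinant is large, each hyperplane nevertheless contains a rationally defined Siegel upper half space which meets no other hyperplane. Subvarieties of the moduli space which avoid the discriminant were studied by Borcherds, Katzarkov, Pantev and Shepherd-Barron \cite{BKPS}, with examples coming from Kummer surfaces. Ours are obtained from Siegel's mean value formula.

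For K3 surfaces, the closest earlier result of which we are aware is due to Sheridan and Smith \cite{SS}, who used \cite{BB} to produce infinitely generated symplectic Torelli groups. We do not determine all K3 surfaces for which residual finiteness fails. In particular, we say nothing about Picard numbers $2$, $3$ and $4$.

Section 2 collects the results we quote. In Section 3 we prove the statement on fundamental groups and deduce Theorem \ref{main}. Proposition \ref{further} is proved in Section 4, and the last section deals with polarised and symplectic K3 surfaces.
\smallskip

\noindent
\textbf{Conventions.} Varieties are defined over $\IC$, and autoequivalences are exact, $\IC$-linear and taken up to isomorphism. Lattices are integral and non-degenerate. We write $x^2$ for $(x,x)$, and a \emph{root} is a vector of square $-2$. The hyperbolic plane is denoted by $U$, and $E_8$ is negative definite.

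\section{Preliminaries}

\subsection{Finite residuals}
The \emph{finite residual} $R(G)$ of a group $G$ is the intersection of its finite index subgroups, so $G$ is residually finite if and only if $R(G)=1$. Let $R_0(G)\subset R(G)$ be the union of the groups $R(G')$, where $G'$ runs through the finitely generated subgroups of $G$. This is a normal subgroup, and any homomorphism $G_1\to G_2$ maps $R_0(G_1)$ into $R_0(G_2)$. By Malcev's theorem finitely generated linear groups are residually finite. Hence every finite-dimensional representation of $G$ is trivial on $R_0(G)$.

\begin{thm}[\cite{De}]\label{deligne}
Let $\Gamma\subset\Sp_4(\IZ)$ be a subgroup of finite index and $\widetilde\Gamma$ its preimage in the universal cover of $\Sp_4(\IR)$. For every $z\in\pi_1(\Sp_4(\IR))\subset\widetilde\Gamma$, the element $z^2$ lies in all finite index subgroups of $\widetilde\Gamma$.
\end{thm}

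Since $\widetilde\Gamma$ is finitely generated, we have $z^2\in R_0(\widetilde\Gamma)$.

\subsection{Lattices}\label{lattices}
For a lattice $L$, let $\ell(L)$ be the minimal number of generators of $L^\vee/L$. We use two results of Nikulin \cite[Cor.\ 1.13.3 and 1.13.5]{Ni} on an even indefinite lattice $L$ of rank at least $3$.
\begin{enumerate}
\item If $\operatorname{rk}L\geq \ell(L)+2$, then $L$ is the only lattice in its genus.
\item If $\operatorname{rk}L\geq \ell(L)+3$, then $U$ is an orthogonal summand of $L$.
\end{enumerate}
By (1), the lattice $U^2\oplus W$ depends only on the genus of the even lattice $W$. By (2), applied twice, an even lattice $L$ of signature $(2,m)$ and rank at least $\ell(L)+5$ is of the form $U^2\oplus W$ with $W$ negative definite.

If $W$ is a definite lattice, $\min W$ denotes the smallest value of $|w^2|$ on non-zero vectors. By Minkowski's reduction theory, see \cite[Ch.\ 12]{Ca}, there are constants $\kappa_r>0$ such that every definite lattice of rank $r$ has a basis $w_1,\ldots,w_r$ with
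\begin{equation}\label{reduced}
\Bigl|\Bigl(\sum t_iw_i\Bigr)^2\Bigr|\geq\kappa_r\sum t_i^2\,|w_i^2|\qquad\text{for all }t_1,\ldots,t_r\in\IR.
\end{equation}

\subsection{Siegel's formula}
Let $W$ be a positive definite lattice of rank $r\geq3$ and determinant $D$, and let $n$ be a positive integer. Count the vectors of square $n$ in each lattice $W'$ of the genus of $W$, and average with weights proportional to $1/|{\rm O}(W')|$. By \cite{Si}, the result is
\begin{equation}\label{siegel}
\frac{\pi^{r/2}}{\Gamma(r/2)}\,n^{r/2-1}D^{-1/2}\prod_p\alpha_p,
\end{equation}
where
\[\alpha_p=\lim_{k\to\infty}p^{k(1-r)}\,\#\{x\in W/p^kW\mid x^2\equiv n \bmod p^k\}.\]
If $p\nmid 2nD$, the limit is attained at $k=1$, and counting points on a smooth affine quadric gives $\alpha_p\leq 1+p^{-(r-1)/2}$.

\subsection{Period domains}\label{period}
Let $N$ be an even lattice of signature $(2,\rho)$. The vectors $\Omega\in N_\IC$ whose real and imaginary parts span a positive definite plane form an open set with two components. We fix one of them, call it $\kp$, and put
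\[\kp_0=\kp\setminus\bigcup_{\delta\in N,\ \delta^2=-2}\delta^\perp.\]
The deleted hyperplanes are locally finite in $\kp$. Let $\Ot(N)$ be the group of isometries which preserve $\kp$ and act trivially on $N^\vee/N$. We write $\Pi(N)$ for the orbifold fundamental group of $[\kp_0/\Ot(N)]$. Its elements are pairs consisting of some $g\in\Ot(N)$ and a lift of $g$ to the universal cover of $\kp_0$.

Two kinds of elements of the subgroup $\pi_1(\kp_0)\subset\Pi(N)$ will matter. The first is the class $\zeta$ of the loop $\theta\mapsto e^{i\theta}\Omega$, which is central. The second is the \emph{meridian} $\mu_\delta$ of a root $\delta$. It is the boundary of a small complex disc transverse to $\delta^\perp$ at a point which lies on no other hyperplane. It is well defined up to conjugation, because the set of such points is connected.

\subsection{Stability conditions}
The algebraic Mukai lattice of a K3 surface $X$ is $N(X)=U\oplus\NS(X)$. It has signature $(2,\rho(X))$ and contains the root $v(\ko_X)=(1,0,1)\in U$. Its orthogonal complement in the unimodular Mukai lattice is the transcendental lattice, so $\ell(N(X))\leq22-\rho(X)$. We take for $\kp$ the component containing $\exp(i\omega)$ for $\omega$ ample.

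Let $\Stab^\dagger(X)$ be the distinguished component of the space of stability conditions. Let $G^\dagger$ be the group of autoequivalences which preserve it and act trivially on the transcendental lattice. By \cite[Thm.\ 1.1]{Br}, the central charge defines a Galois covering $\Stab^\dagger(X)\to\kp_0$, whose group is the kernel of $G^\dagger\to\Ot(N(X))$. The latter homomorphism is surjective; see the appendix of \cite{Ha}. Hence every element of $\Pi(N(X))$ descends from the universal cover to $\Stab^\dagger(X)$, and we obtain a homomorphism
\[\Theta\colon\Pi(N(X))\longrightarrow G^\dagger\subset\Aut(\Db(X)).\]
We do not need to know whether $\Theta$ is injective. Up to conjugation,
\begin{equation}\label{theta}
\Theta(\zeta)=[\pm2],\qquad\Theta(\mu_{v(\ko_X)})=T_\ko^{\pm2}.
\end{equation}
The first identity comes from the action of $\IC$ on stability conditions. The second follows from \cite[Thm.\ 12.1]{Br}. Indeed, near $\exp(i\omega)$, where $\omega$ is a general real ample class with $\omega^2=2$, the geometric chamber maps onto the complement of a real half-hyperplane bounded by $v(\ko_X)^\perp$. The two sides of this cut are the walls of type $(A^\pm)$ for $A=\ko_X$, and $T_\ko^2$ takes one to the other.

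\begin{lemma}\label{infiniteorder}
No non-zero power of $T_\ko$ is a shift.
\end{lemma}

\begin{proof}
We have $T_\ko(\ko_X)\simeq\ko_X[-1]$. A general line bundle $F$ of degree $g-1$ on a smooth curve of genus $g$ in $X$ has no cohomology, so $T_\ko(F)\simeq F$.
\end{proof}

\section{Proofs of the main results}

\subsection{Sublattices which avoid the roots}
Let $N$ be an even lattice of signature $(2,\rho)$. Given a sublattice $M\subset N$ and $y\in N_\IQ$, we write $y=y_M+y'$ with $y_M\in M_\IQ$ and $y'$ orthogonal to $M$.

\begin{definition}
A \emph{Siegel sublattice} is a sublattice $M\subset N$ of signature $(2,3)$ which contains an isotropic plane. It \emph{avoids} a root $\eta\in N$ if $\eta_M\neq0$ and $\eta_M^2\geq0$.
\end{definition}

The orthogonal complement of a positive plane in $M_\IR$ is negative definite. Therefore, if $M$ avoids $\eta$, the hyperplane $\eta^\perp$ does not meet $\kp\cap M_\IC$.

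\begin{proposition}\label{criterion}
Let $M\subset N$ be a Siegel sublattice.
\begin{enumerate}
\item If $M$ avoids all roots, then $\zeta^2\in R_0(\Pi(N))$.
\item If $M$ is orthogonal to a root $\delta$ and avoids all roots other than $\pm\delta$, then $\zeta^2\mu_\delta^{-2}\in R_0(\Pi(N))$.
\end{enumerate}
\end{proposition}

\begin{proof}
The space $M_\IQ$ has dimension $5$ and Witt index $2$, so $\Spin(M_\IQ)\simeq\Sp_4$ over $\IQ$. Choose a finite index subgroup $\Gamma\subset\Sp_4(\IZ)$ which preserves $M$ and acts trivially on $M^\vee/M$. Let $\Sp_4(\IR)$ act on $N_\IR$ by the identity on $M^\perp$. For $y\in N^\vee$ we have $y_M\in M^\vee$, hence
\[\gamma y-y=\gamma y_M-y_M\in M\qquad\text{for all }\gamma\in\Gamma.\]
So $\Gamma$ preserves $N$ and acts trivially on $N^\vee/N$. It also preserves $\kp$, since $\Sp_4(\IR)$ is connected. This gives a homomorphism $\Gamma\to\Ot(N)$.

Consider the connected manifold
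\[Q=\{\Omega\in\kp\cap M_\IC\mid\Omega^2=0,\ (\Omega,\overline\Omega)=2\}\]
with its commuting actions of $\Sp_4(\IR)$ and the unit circle $S^1$, and fix $\Omega_0\in Q$. Rotate simultaneously through the angle $\theta\in[0,2\pi]$ in the positive plane of $\Omega_0$ and in a negative plane of $M_\IR$ orthogonal to it. Each of the two full rotations lifts to a path from $1$ to $-1$ in the spin group. Their product therefore defines an element $z\in\pi_1(\Sp_4(\IR))$. Choosing the direction of rotation suitably, its orbit in $Q$ is the loop $e^{i\theta}\Omega_0$.

The universal cover of $\Sp_4(\IR)$ acts on that of $Q$. Consequently, any $\Gamma$-equivariant continuous map $j\colon Q\to\kp_0$ induces a homomorphism $\widetilde\Gamma\to\Pi(N)$ which sends $z$ to the class of the loop $j(e^{i\theta}\Omega_0)$. By Theorem \ref{deligne}, the square of this class lies in $R_0(\Pi(N))$.

In case (1) we have $Q\subset\kp_0$. We take for $j$ the inclusion, and the class is $\zeta$.

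In case (2) the only hyperplane meeting $Q$ is $\delta^\perp$, which contains $Q$. For $\Omega\in Q$ put
\[\epsilon_0(\Omega)=\sup\{t\leq1\mid\Omega+u\delta\in\kp_0\text{ for all }u\in\IC\text{ with }0<|u|\leq t\}.\]
This function is invariant under $\Gamma\times S^1$. As the hyperplanes are locally finite and $(\Omega+u\delta,\delta)=-2u$, it is locally bounded below by positive constants. The group $\Gamma\times S^1$ acts properly on $Q$, so a partition of unity on the quotient provides a continuous invariant function $\epsilon$ with $0<\epsilon<\epsilon_0$. Define
\[j(\Omega)=\Omega+\epsilon(\Omega)\delta.\]
This map is $\Gamma$-equivariant because $\Gamma$ fixes $\delta$. Now consider the torus
\[(\theta,\varphi)\longmapsto e^{i\theta}\bigl(\Omega_0+\epsilon(\Omega_0)e^{i\varphi}\delta\bigr)\]
in $\kp_0$. Its coordinate circles represent $\zeta$ and $\mu_\delta$, and the loop $j(e^{i\theta}\Omega_0)$ is given by $\varphi=-\theta$. Its class is thus $\zeta\mu_\delta^{-1}$.
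\end{proof}

\subsection{Lattices of large determinant}
We look for Siegel sublattices $M$ which contain no roots and for which the quotient by $M$ has no short vectors. We start with two lemmas on definite lattices.

\begin{lemma}\label{largemin}
Let $r\geq5$ and $C\geq1$. Every genus of definite lattices of rank $r$ whose determinant is sufficiently large in absolute value contains a lattice $W$ with $\min W>C$.
\end{lemma}

\begin{proof}
We may assume that the genus is positive definite, of determinant $D$. Let $1\leq n\leq C$. We first claim that $\alpha_p\leq8C$ for every prime $p$. Let $v$ be the $p$-adic valuation of $n$ and let $k>v$. Multiplication by a unit $u$ shows that the congruences $x^2\equiv n$ and $x^2\equiv u^2n$ modulo $p^k$ have equally many solutions. As $u$ varies, $u^2n$ runs through at least $p^{k-v}/8$ residue classes, because at least one quarter of the units modulo $p^{k-v}$ are squares. The number of solutions is therefore at most $8p^{v}p^{k(r-1)}$. This gives $\alpha_p\leq8p^v\leq8C$.

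For $p\nmid2nD$ we have $\alpha_p\leq1+p^{-2}$. If $\nu$ is the number of prime divisors of $2nD$, it follows that
\[\prod_p\alpha_p\leq 2\,(8C)^{\nu}=O(D^{1/4}),\]
with an implied constant depending only on $C$. By (\ref{siegel}), the average over the genus of the number of non-zero vectors of square at most $C$ is $O(D^{-1/4})$. For large $D$ it is less than $1$, so some lattice in the genus has no such vector.
\end{proof}

\begin{lemma}\label{quotient}
Let $W$ be a definite lattice of rank $r$. Every non-zero class in $W/2W$ has a primitive representative $x$ such that
\[|(w-tx)^2|\geq\tfrac14\kappa_r\min W\qquad\text{for all }w\in W\setminus\IZ x\text{ and }t\in\IR.\]
\end{lemma}

\begin{proof}
Take a basis as in (\ref{reduced}) and the representative $x=\sum\varepsilon_iw_i$ with $\varepsilon_i\in\{0,1\}$. Let $w=\sum n_iw_i\notin\IZ x$. Either $n_i\neq0$ for some $i$ with $\varepsilon_i=0$, or $n_i\neq n_j$ for some $i,j$ with $\varepsilon_i=\varepsilon_j=1$. In both cases some coordinate of $w-tx$ has absolute value at least $1/2$.
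\end{proof}

\begin{proposition}\label{construction}
Let $r\geq7$ and $L\simeq U^2\oplus W$, where $W$ is even and negative definite of rank $r$. If $|\det L|$ is sufficiently large in terms of $r$, then $L$ has a primitive Siegel sublattice $M$ such that
\begin{enumerate}
\item[(a)] $y^2\in4\IZ$ for all $y\in M$;
\item[(b)] $(y')^2<-8$ for all $y\in L\setminus M$.
\end{enumerate}
\end{proposition}

\begin{proof}
We are free to replace $W$ by any lattice in its genus. By Lemma \ref{largemin} we may thus assume $\kappa_r\min W>128$.

The function $w\mapsto w^2/2$ defines a quadratic form on the $\mathbb F_2$-vector space $W/2W$, whose polar form is the reduction of $(\ ,\ )$. By the Chevalley--Warning theorem, a quadratic form in at least three variables has a non-trivial zero $\xi$. The form descends to $\xi^\perp/\xi$, and the dimension drops by at most two. Since $r\geq7$, we find a three-dimensional subspace on which the form vanishes identically. Lift a basis of it to vectors $x,b_1,b_2\in W$, with $x$ chosen as in Lemma \ref{quotient}. Their squares are divisible by $4$ and their pairwise products are even.

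Let $e_1,f_1$ and $e_2,f_2$ be standard bases of the two copies of $U$, and put
\[g_i=2f_i+b_i-\frac{b_i^2}{4}\,e_i,\qquad M=\langle e_1,e_2,g_1,g_2,x\rangle.\]
We have $e_i^2=g_i^2=0$ and $x^2\in4\IZ$, and all products of two generators are even. This proves (a).

The five generators are independent modulo every odd prime, because $x$ is primitive. They are independent modulo $2$, because $x,b_1,b_2$ are. Hence $M$ is primitive. The plane $J=\langle e_1,e_2\rangle_\IQ$ is isotropic and pairs non-degenerately with $\langle g_1,g_2\rangle_\IQ$, and $M_\IQ\cap J^\perp=J\oplus\IQ x$ with $x^2<0$. So $M$ is a Siegel sublattice.

For (b), let $y\in L\setminus M$. Since $2f_i\equiv-b_i$ modulo $M$, there is $w\in W$ with $2y\equiv w$ modulo $M$. Then $2y'=w'$, and $w\notin\IZ x$ because $M$ is primitive. Both $w$ and $w'$ are orthogonal to $J$, so $w_M\in J\oplus\IQ x$. Thus $w'\equiv w-tx$ modulo $J$ for some $t\in\IQ$, and Lemma \ref{quotient} gives
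\[4(y')^2=(w-tx)^2\leq-\tfrac14\kappa_r\min W<-32.\qedhere\]
\end{proof}

\begin{thm}\label{periodthm}
There is a constant $c$ with the following property. Let $N$ be an even lattice of signature $(2,\rho)$ with $14\leq\rho\leq20$, $\ell(N)\leq22-\rho$ and $|\det N|\geq c$. Then $N$ contains a sublattice as in Proposition \ref{criterion}(1) and, for every root $\delta$, a sublattice as in Proposition \ref{criterion}(2). Consequently, $R_0(\Pi(N))$ contains $\zeta^2$ and all the $\mu_\delta^2$.
\end{thm}

\begin{proof}
We have $\operatorname{rk}N\geq\ell(N)+5$, so by Subsection \ref{lattices} we can apply Proposition \ref{construction} to $L=N$. Only finitely many ranks occur, so one constant works for all of them. A root $\eta$ does not lie in the resulting $M$ by (a). By (b) we then get $\eta_M^2=-2-(\eta')^2>0$. Hence $M$ avoids all roots.

Now fix a root $\delta$ and let $L=\delta^\perp\subset N$. The index of $L\oplus\IZ\delta$ in $N$ is at most $2$, so $|\det L|\geq|\det N|/2$. The group $L^\vee/L$ is a quotient of $N^\vee/L$, which is an extension of $N^\vee/N$ by $N/L\simeq\IZ$. Thus $\ell(L)\leq23-\rho$. Since $\rho\geq14$, we have $\operatorname{rk}L=\rho+1\geq\ell(L)+5$. After enlarging $c$, Proposition \ref{construction} yields a primitive Siegel sublattice $M\subset L$.

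Let $\eta\in N$ be a root. Write $2\eta=y+t\delta$ with $t=-(\eta,\delta)$ and $y\in L$, so that
\[y^2=2t^2-8.\]
If $y\notin M$, then (b) gives
\[4\eta_M^2=y_M^2=2t^2-8-(y')^2>0,\]
and $M$ avoids $\eta$.

If $y\in M$, then $t$ is even by (a), say $t=2s$. The vector $y/2=\eta-s\delta$ lies in $L$, hence in $M$, and it equals $\eta_M$. Its square $2s^2-2$ is divisible by $4$, so $s$ is odd and $\eta_M^2\geq0$. Moreover, $\eta_M=0$ only if $\eta=\pm\delta$. Therefore $M$ avoids every root other than $\pm\delta$.

By Proposition \ref{criterion}, the subgroup $R_0(\Pi(N))$ contains $\zeta^2$ and $\zeta^2\mu_\delta^{-2}$, hence also $\mu_\delta^2$.
\end{proof}

\begin{remark}
Some assumption on the determinant is needed. For $N=U^2\oplus E_8^2$ there is a Borcherds product which vanishes exactly on the root hyperplanes; see \cite{BKPS}. A power of it is an $\Ot(N)$-invariant function $\kp_0\to\IC^*$. It induces a homomorphism $\Pi(N)\to\IZ$ which is non-zero on the meridians.
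\end{remark}

\subsection{Application to K3 surfaces}

\begin{proof}[Proof of Theorem \ref{main}]
The lattice $N(X)$ satisfies the assumptions of Theorem \ref{periodthm}. Applying $\Theta$ and using (\ref{theta}), we see that $[4]$ and $T_\ko^4$ lie in $R_0(\Aut(\Db(X)))$. They are therefore contained in every finite index subgroup and killed by every finite-dimensional representation. The image of $T_\ko^4$ lies in $R_0(\Aut(\Db(X))/\IZ[1])$, and it is non-trivial by Lemma \ref{infiniteorder}.
\end{proof}

\begin{example}
For suitable lattices Siegel's formula is not needed. Let $X$ be a K3 surface with $\NS(X)=U\oplus W$ and $W=\langle-36\rangle^3$. In the proof of Proposition \ref{construction} take for $x,b_1,b_2$ the orthogonal basis of $W$. Then $(w-tx)^2\leq-36$ for $w\notin\IZ x$, so (a) and (b) hold for $L=N(X)$. The resulting sublattice avoids all roots, and $[4]$ lies in every finite index subgroup of $\Aut(\Db(X))$.
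\end{example}

\section{Smaller Picard numbers and Hilbert schemes}

The hypothesis of Proposition \ref{criterion}(2) passes from $N$ to any sublattice which contains $M$ and $\delta$. This allows us to lower the Picard number.

\begin{lemma}\label{lowrank}
For every $\rho$ with $5\leq\rho\leq20$ there are a K3 surface $X$ of Picard number $\rho$ and an integer $m$ such that $T_\ko^4[m]\in R_0(\Aut(\Db(X)))$.
\end{lemma}

\begin{proof}
Choose a K3 surface $X_1$ of Picard number $20$ with $|\det\NS(X_1)|\geq c$. Let $M\subset N(X_1)=U\oplus\NS(X_1)$ be the sublattice provided by Theorem \ref{periodthm} for $\delta=(1,0,1)\in U$. As $M+U$ has rank at most $7$, it is contained in a primitive subgroup $N\subset N(X_1)$ of rank $\rho+2$. The orthogonal complement of $M$ is negative definite, so $N$ is non-degenerate of signature $(2,\rho)$.

We have $N=U\oplus P$ for a primitive sublattice $P\subset\NS(X_1)$ of signature $(1,\rho-1)$. By the surjectivity of the period map there is a projective K3 surface $X$ with $\NS(X)\simeq P$. Every root of $N\simeq N(X)$ is a root of $N(X_1)$, so Proposition \ref{criterion}(2) applies to $M\subset N(X)$. We conclude by (\ref{theta}).
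\end{proof}

Recall the equivalence $\Db(X^{[n]})\simeq\Db_{\mathfrak S_n}(X^n)$ of \cite{BKR} and \cite{Hai}. By \cite{Pl}, taking box powers of Fourier--Mukai kernels defines a homomorphism
\[\Aut(\Db(X))\longrightarrow\Aut(\Db(X^{[n]})),\qquad\Phi\longmapsto\Phi^{\boxtimes n}.\]

\begin{proof}[Proof of Proposition \ref{further}]
Take $X$ and $\Phi=T_\ko^4[m]$ as in Lemma \ref{lowrank}. Then $\Phi^{\boxtimes n}$ lies in $R_0(\Aut(\Db(X^{[n]})))$. Let $F$ be the sheaf from the proof of Lemma \ref{infiniteorder}. On underlying complexes, $\Phi^{\boxtimes n}$ shifts $\ko_X^{\boxtimes n}$ by $n(m-4)$ and $F^{\boxtimes n}$ by $nm$. So it is non-trivial modulo shifts.
\end{proof}

\section{Polarised and symplectic K3 surfaces}

\subsection{The fundamental group of the moduli stack}
Consider the lattice
\[N_d=U^2\oplus E_8^2\oplus\langle-2d\rangle\]
of signature $(2,19)$. It satisfies the assumptions of Theorem \ref{periodthm} as soon as $2d\geq c$, which we assume from now on.

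Sending $\Omega$ to the oriented plane spanned by its real and imaginary parts gives a principal $\GL_2^+(\IR)$-bundle $\kp_0\to\kd_0$. Here $\kd_0$ is the complement of the root hyperplanes in the Hermitian symmetric domain of $N_d$. The global Torelli theorem and the surjectivity of the period map identify $\km_d$ with the orbifold $[\kd_0/\Ot(N_d)]$; see \cite[Ch.\ 6]{Hu}. Hence
\begin{equation}\label{pione}
\pi_1(\km_d)\simeq\Pi(N_d)/\langle\zeta\rangle.
\end{equation}
The reflection in a root $\delta$ belongs to $\Ot(N_d)$. Half of the meridian of $\delta^\perp$ therefore closes up to an element $\tau_\delta\in\pi_1(\km_d)$ with $\tau_\delta^2=\mu_\delta$. The conjugates of the $\tau_\delta$ are the loops around \emph{nodal degenerations}. By this we mean polarised families over a disc with smooth total space, whose central fibre has a single ordinary double point.

\begin{proof}[Proof of Theorem \ref{symplectic}(1)]
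By Theorem \ref{periodthm} we have $\tau_\delta^4\in R_0(\pi_1(\km_d))$ for every root $\delta$. This proves the claim about local systems.

It remains to see that one of these elements is non-trivial. The lattice $U\oplus E_8^2\oplus\langle-2d\rangle$ embeds primitively into the K3 lattice, so it is the N\'eron--Severi lattice of some K3 surface $X$, and $N(X)\simeq N_d$. By (\ref{theta}) and (\ref{pione}), $\Theta$ induces a homomorphism
\[\pi_1(\km_d)\longrightarrow\Aut(\Db(X))/\IZ[1].\]
For $\delta=v(\ko_X)$ it sends $\tau_\delta^4$ to a conjugate of $T_\ko^{\pm4}$, which is non-trivial by Lemma \ref{infiniteorder}.
\end{proof}

\subsection{Symplectic mapping class groups}
Let $(S,H)\in\km_d$ and let $\omega$ be a K\"ahler form of class $H$. Such forms make up a convex set, so Moser's argument gives a monodromy homomorphism
\begin{equation}\label{monodromy}
\pi_1(\km_d)\longrightarrow\pi_0\Symp(S,\omega).
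\end{equation}
It sends the loop around a nodal degeneration to the Dehn twist $t_V$ along the Lagrangian vanishing sphere $V$; see \cite{Se2} and \cite{SS}.

We also use the following theorem of Seidel \cite[Sect.\ 5]{Se1}. If a symplectic K3 surface contains an $A_3$-chain $V_1,V_2,V_3$ of Lagrangian spheres, then no two of the spheres $t_{V_2}^{2k}(V_1)$, $k\in\IZ$, are Lagrangian isotopic. In particular, $t_{V_2}$ has infinite order in the symplectic mapping class group.

\begin{proof}[Proof of Theorem \ref{symplectic}(2)]
Applying (\ref{monodromy}) to the elements $\tau_\delta^4$, we find that $t_V^4\in R_0(\pi_0\Symp(S,\omega))$ for every vanishing sphere $V$.

Choose a primitive sublattice $A_3\subset E_8\subset N_d$. A very general period orthogonal to it gives a polarised K3 surface with one $A_3$-singularity. The vanishing cycles of this singularity provide an $A_3$-chain of vanishing spheres $V_1,V_2,V_3$ in $(S,\omega)$. By Seidel's theorem $t_{V_2}^4\neq1$, so $\pi_0\Symp(S,\omega)$ is not residually finite.
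\end{proof}

\end{document}
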